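\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\parskip\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{question}{Question}[section]
\newtheorem{example}{Example}[section]
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\rel}{t_{\mathrm{rel}}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\cp}{\mathrm{cap}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{A spectral characterization for independence\\ of the uncovered set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

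\begin{abstract}
Run simple random walk on a vertex-transitive graph of bounded degree with $n$ vertices, up to a time at which a coupon collector would miss a fraction $p\ge(\log n)^5/n$ of them. We prove that the set of unvisited vertices is close in total variation to an i.i.d.\ set iff the expected number of adjacent pairs in it vanishes and the spectral-gap is much larger than $p\log n$. We also give a necessary and sufficient condition for a broad class of transitive chains of unbounded degree, and a quantitative bound which requires neither transitivity nor reversibility.
\end{abstract}

\tableofcontents

\section{Introduction}

A recurring question about a finite Markov chain is how far its covering process resembles that of a coupon collector. On vertex-transitive graphs the known answers are spectral. Hermon \cite{H} proved that the cover time is concentrated iff it is much larger than the relaxation-time, and asked which notion of transience yields finer coupon collector behaviour. For bounded degree, Berestycki, Hermon and Teyssier \cite{BHT} proved that the last $O(1)$ unvisited vertices are asymptotically independent iff $\mathrm{Diam}^2\log n\ll n$, where $n$ is the number of vertices. Equivalently, the relaxation-time is $o(n/\log n)$.

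These results concern the very end of the covering process. We consider the whole \emph{uncovered set}
\[U(t):=\{y\in V:T_y>t\}\]
at earlier times, when it may have polynomial size, and we determine when its law is close in total variation to a product measure.

Throughout, $(X_s)$ is the continuous-time rate 1 version of an irreducible chain with transition matrix $P$ on a set $V$ of size $n$. Unless stated otherwise it starts from its stationary distribution $\pi$. We write $T_S$ for the hitting time of $S\subset V$, and
\[\alpha_S:=\E_\pi[T_S],\qquad \alpha:=\sum_y\pi(y)\alpha_y,\qquad g(x,y):=1-\frac{\E_x[T_y]}{\alpha_y}.\]
Thus $\alpha$ is the \emph{average hitting time} and $g$ is the Green function, normalized to be 1 on the diagonal. In the reversible case $0=\la_1<\la_2\le\dots\le\la_n$ are the eigenvalues of $L:=I-P$, and $\rel:=1/\la_2$. The chain is \emph{transitive} if the permutations of $V$ preserving $P$ act transitively. In that case we put
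\[u:=t/\alpha,\qquad p:=e^{-u},\qquad \rho:=\max_{x\ne y}g(x,y),\qquad \cD(t):=\TV\big(U(t),\Ber(p)\big),\]
where $\Ber(p)$ contains each state independently with probability $p$. Limits are taken along a sequence of chains with $n\to\infty$, whose index we suppress.\footnote{We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ not depending on the index, and $a\asymp b$ if $a\lesssim b\lesssim a$. The letters $c,C$ denote positive constants of this kind, which may change from line to line.}

\begin{theorem}\label{t:1}
Consider simple random walk on a sequence of finite connected vertex-transitive graphs of bounded degree. Let $t\ge\alpha$ be such that $np\ge(\log n)^5$. Then $\cD(t)\to0$ iff
\begin{equation}\label{e:crit}
n\,p^{2/(1+\rho)}\to0\qquad\text{and}\qquad p\,\rel\log n\to0.
\end{equation}
If $\rel\log n=o(n)$, this equivalence holds for all $t\ge\alpha$ with $np\gtrsim1$. Moreover, in that case if \eqref{e:crit} fails then $\TV(U(t),\Ber(\tilde p))\not\to0$ for every choice of the densities $\tilde p$.
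\end{theorem}

The first condition in \eqref{e:crit} is local: it rules out adjacent uncovered vertices. The second is global, and for $p\asymp1/n$ it is the condition of \cite{BHT}. At time $t=a\alpha\log n$ with $a\in(0,1)$ fixed, the theorem gives $\cD(t)\to0$ if $a>a_*$ and $\cD(t)\not\to0$ if $a<a_*$, where
\begin{equation}\label{e:astar}
a_*:=\limsup\ \max\Big\{\frac{1+\rho}2,\ \frac{\log\rel}{\log n}\Big\}.
\end{equation}
In particular, the uncovered set is asymptotically i.i.d.\ at some such time iff $\rel\le n^{1-c}$ for some $c>0$ and all large $n$. (We show below that this bound keeps $\rho$ away from 1.) If the graphs are also edge-transitive then $\rho=1-(n-1)/\alpha$ and $\alpha=\sum_{i\ge2}1/\la_i$, so the spectrum alone determines $a_*$.

Our second result allows arbitrary degrees and weights. Call a sequence of reversible transitive chains \emph{spectrally transient} if
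\begin{equation}\label{e:ST}
\alpha\lesssim n\qquad\text{and}\qquad\min_{2\le j\le n^{1-\eps}}\frac{n\la_j}{j\log n}\to\infty\quad\text{for every }\eps>0.
\end{equation}
This holds whenever $\alpha\lesssim n$ and $\rel=n^{o(1)}$. For graphs of bounded degree it is equivalent to $\rel\log n=o(n)$. Under \eqref{e:ST}, two given states $x,y$ are both uncovered with probability asymptotic to $p^{2/(1+g(x,y))}$. Hence
\[\Delta(t):=\sum_{x\ne y}\big(p^{1/(1+g(x,y))}-p\big)^2\]
is a squared Hellinger-type distance between the two-point functions of $U(t)$ and $\Ber(p)$. The next theorem says that pairs decide everything.

\begin{theorem}\label{t:2}
Consider a spectrally transient sequence, and times $t$ with $np\gtrsim1$ and $np^2\log^2n\to0$. Then $\cD(t)\to0$ iff $\Delta(t)\to0$. In particular, let $t=a\alpha\log n$ with $a\in(\frac12,1]$ fixed, and put
\[a_{**}:=\limsup\ \max\Big\{\frac{1+\rho}2,\ \frac{\log\sum_{i\ge2}\la_i^{-2}}{2\log n}\Big\}.\]
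Then $\cD(t)\to0$ if $a>a_{**}$, and $\cD(t)\not\to0$ if $a<a_{**}$.
\end{theorem}

In both theorems sufficiency comes from a bound for general chains. Let $u:=t/\alpha$, $p_S:=e^{-t/\alpha_S}$, $m:=\sum_yp_y$ and
\[\gamma^2:=\max_y\sum_x\pi(x)g(x,y)^2,\qquad\omega:=-\min_{x,y}g(x,y),\qquad\bar g(y,z):=\max\{|g(y,z)|,|g(z,y)|\}.\]

\begin{theorem}\label{t:3}
For every $K\ge1$ there is $C_K$ with the following property. Consider an irreducible chain on $n\ge3$ states, not necessarily reversible or transitive, and a time $t$. Assume that $u/\log n$ and all the ratios $\alpha_y/\alpha$ lie in $[1/K,K]$, that $u\omega\le K$, and that $m\ge1/K$. Then
\[\TV\Big(U(t),\bigotimes_y\Ber(p_y)\Big)\le C_K\,\cE^{1/3},\quad\text{where}\quad\cE:=(mu\gamma)^2+\sum_{y\ne z}p_{\{y,z\}}\min\{1,u^2\bar g(y,z)^2\}.\]
\end{theorem}

The point of Theorem \ref{t:3} is that the Green function enters through its \emph{square}. The usual Chen--Stein bound \cite{AGG} involves first powers of the correlations, and on a three-dimensional torus their sum already diverges well above the threshold. We instead replace the chain by independent deletion of states, one stretch of time of length about $\alpha$ after another, starting from the end. The deletions already made smooth the test function, so Parseval's identity controls its derivatives in $\ell^2$. A corrector built from $g$ then expresses the cost of the next replacement through a Hilbert--Schmidt norm.

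\begin{example}\label{ex}
Let $t=a\alpha\log n$ with $a\in(0,1)$, and let $\varrho_d$ be the return probability of simple random walk on $\Z^d$.
\begin{itemize}
\item[(i)] On $\Z_N^2\times\Z_{\lfloor N^b\rfloor}$ with $b\in(0,1]$ we have $a_*=\max\{\frac{1+\varrho_3}2,\frac2{2+b}\}$. For $b\le0.98$ the second term is the larger. There is then a range of $a$ in which, with high probability, no two uncovered vertices are adjacent, and yet $U(t)$ is not asymptotically i.i.d.
\item[(ii)] On $\Z_N^d$ with $d\ge3$ we have $a_*=\frac{1+\varrho_d}2$.
\item[(iii)] On the hypercube, $\cD(t)\to0$ for all $a>\frac12$.
\item[(iv)] On $d$-regular expanders of diverging girth, transitive or not, $U(t)$ is close to $\bigotimes_y\Ber(p_y)$ for $a>\frac d{2(d-1)}$. In the transitive case this threshold is sharp.
\end{itemize}
\end{example}

\subsection{Related work}
Belius \cite{Bel} established Gumbel fluctuations for the cover time of $\Z_N^d$, $d\ge3$. The universality theorem of \cite{BHT} is the closest predecessor of Theorem \ref{t:1}. It treats the window $np\asymp1$, and the idea that correlations at macroscopic distances obstruct independence appears there.

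For fixed $a<1$, the earlier total variation results that we know of concern $\Z_N^d$. Miller and Sousi \cite{MS} proved independence for $a$ close to 1, and disproved it for $a<\frac{1+\varrho_d}2$ by counting adjacent pairs. Olesker-Taylor and Sousi \cite{OS} proved it for $a>\frac34(d-\frac23)/(d-1)$. Pr\'evost, Rodriguez and Sousi \cite{PRS} reached $\frac{1+\varrho_d}2$ for a weaker notion of proximity, which allows sprinkling. Example \ref{ex}(ii) is the value predicted for total variation (see \cite[Question 1]{MS} and \cite[\S1.1]{BHT}), and Example \ref{ex}(i) shows that this local prediction is wrong for general transitive graphs. Miller and Peres \cite{MP} work on general graphs, but ask whether $U(t)$ can be detected when it is hidden in i.i.d.\ noise.

Our interpolation is a form of Lindeberg's replacement method combined with Barbour's generator approach to Stein's method \cite{Bar}. Correctors of the kind we use are standard in homogenization \cite{KV}. Lemma \ref{l:ST}(e) follows the approach of Aldous and Brown \cite{AB}; see \cite{BHT2} for refinements of their estimates on transitive graphs. For bounded degree we rely on a growth theorem of Tessera and Tointon \cite{TT1,TT2} and on the spectral embedding of Lyons and Oveis Gharan \cite{LO}.

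\subsection{Organization of this note}
Section \ref{s:open} lists what remains open, and \S\ref{s:pre} collects estimates on hitting times. Theorem \ref{t:3} is proved in \S\ref{s:up}, and Theorems \ref{t:1} and \ref{t:2} in \S\ref{s:low}. Example \ref{ex} is treated in \S\ref{s:ex}.

\section{Open Problems}\label{s:open}
Our lower bounds show that the distance does not vanish. They do not identify its limit.
\begin{question}
In Theorem \ref{t:2}, does $\Delta(t)\to\infty$ imply $\cD(t)\to1$? In Theorem \ref{t:1}, what is the limit of $\cD(t)$ when the first condition in \eqref{e:crit} holds and $p\,\rel\log n$ tends to a positive constant?
\end{question}
\begin{question}
When $\rel\log n\gtrsim n$, can the assumption $np\ge(\log n)^5$ in Theorem \ref{t:1} be relaxed to $np\gtrsim1$?
\end{question}
Without \eqref{e:ST}, we expect that $\Delta$ can be dominated by large clusters which typically do not occur. Without reversibility, the two-point function of a transitive chain depends to first order only on $g(x,y)+g(y,x)$, so Theorem \ref{t:3} need not be sharp.
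\begin{question}
What is the necessary and sufficient condition for an arbitrary transitive chain?
\end{question}

\section{Hitting-times preliminaries}\label{s:pre}

\subsection{General chains}
Let $H_s:=e^{-sL}$ and $h_S(x):=\E_x[T_S]$. We use the classical identity \cite[\S2.2]{AF}
\begin{equation}\label{e:green}
\alpha_y\,g(x,y)=\int_0^\infty\Big(\frac{H_s(x,y)}{\pi(y)}-1\Big)ds.
\end{equation}
It shows that $g(\cdot,y)$ has mean zero under $\pi$, and that $\alpha_yLg(\cdot,y)=\one_y/\pi(y)-1$. It also shows that the time-reversed chain has the same $\alpha_y$, and has Green function $g^*(x,y)=g(y,x)\alpha_x/\alpha_y$.

\begin{lemma}\label{l:eq}
For every nonempty $S\subsetneq V$ there is $e\in[0,\infty)^S$ such that
\[h_S=\alpha_S\Big(1-\sum_{y\in S}e_y\,g(\cdot,y)\Big)\qquad\text{and}\qquad\sum_{y\in S}\frac{e_y}{\alpha_y}=\frac1{\alpha_S}.\]
In particular $\sum_ye_yg(x,y)=1$ for $x\in S$. Moreover, $\P_x(T_S>s)\le\exp(1-s/\max h_S)$ for all $x$ and $s$.
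\end{lemma}
\begin{proof}
The function $1-Lh_S$ vanishes off $S$, is positive on $S$ and has mean 1. So it equals $w/\pi$ for a probability vector $w$ on $S$. Then $h_S+\sum_yw_y\alpha_yg(\cdot,y)$ is harmonic with mean $\alpha_S$, hence constant. Take $e_y:=w_y\alpha_y/\alpha_S$.

Let $M:=\max h_S$ and $\Psi(s):=\int_s^\infty\P_x(T_S>r)dr$. The Markov property gives $\Psi\le-M\Psi'$, so $\Psi(s)\le Me^{-s/M}$. For $s\ge M$ we have $\P_x(T_S>s)\le\Psi(s-M)/M$, and for $s<M$ the claim is trivial.
\end{proof}

\begin{lemma}\label{l:two}
Under the assumptions of Theorem \ref{t:3} the following hold for large $n$, with constants depending only on $K$. For $|S|\in\{1,2\}$ and $s\le t$,
\begin{equation}\label{e:tail}
\max_x\P_x(T_S>s)\lesssim e^{-s/\alpha_S}.
\end{equation}
For $|S|=1$ this also holds for the reversed chain. For $y\ne z$,
\begin{equation}\label{e:defect}
\alpha\Big(\frac1{\alpha_y}+\frac1{\alpha_z}-\frac1{\alpha_{\{y,z\}}}\Big)\ge c\,\bar g(y,z)-C\omega.
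\end{equation}
\end{lemma}
\begin{proof}
We may assume $\omega\le\frac12$. For $S=\{y,z\}$ we have $1-e_y=g(y,z)e_z$ and $1-e_z=g(z,y)e_y$, so $e_y,e_z\le2$. Hence for $|S|\le2$ we get $\alpha_S\asymp\alpha$ and $\max h_S\le\alpha_S(1+4\omega)$. As $u\omega\le K$, Lemma \ref{l:eq} gives \eqref{e:tail}. For the reversed chain use $g^*\ge-K^2\omega$.

The left side of \eqref{e:defect} equals $(1-e_y)\alpha/\alpha_y+(1-e_z)\alpha/\alpha_z$, and both $1-e_y$ and $1-e_z$ are at least $-2\omega$. Suppose that $g(y,z)\ge g(z,y)$, so that $\bar g(y,z)\le g(y,z)+2\omega$. If $e_z\ge\frac12$ then $1-e_y\ge\frac12g(y,z)-2\omega$. Otherwise $1-e_z\ge\frac12\ge\frac12g(y,z)$.
\end{proof}

\subsection{Reversible transitive chains}
Fix $o\in V$. For a function $h$ on pairs, write $\langle h\rangle:=\frac1n\sum_yh(o,y)$ and $\|h\|_r:=\langle|h|^r\rangle^{1/r}$. Let $(\phi_i)$ be an orthonormal basis of $L^2(\pi)$ with $L\phi_i=\la_i\phi_i$. By \eqref{e:green}, $\alpha g(x,y)=\sum_{i\ge2}\phi_i(x)\phi_i(y)/\la_i$. By transitivity, the sum of $\phi_i(x)^2$ over an eigenspace equals its dimension. Hence
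\[\alpha=\sum_{i\ge2}\la_i^{-1}\ge\frac{n-1}2,\qquad\alpha^2\gamma^2=\sum_{i\ge2}\la_i^{-2}\ge\rel^2.\]
If $g_I$ is the part of $g$ coming from a set $I$ of indices which is a union of eigenspaces, then
\begin{equation}\label{e:HY}
\|g_I\|_r\le\frac1\alpha\Big(\sum_{i\in I}\la_i^{-r'}\Big)^{1/r'},\qquad2\le r\le\infty,\quad\frac1r+\frac1{r'}=1.
\end{equation}
Indeed, for $r=2$ and $r=\infty$ this holds with arbitrary coefficients on the eigenspaces in place of $1/\la_i$, and the Riesz--Thorin theorem gives the rest. Splitting the integral \eqref{e:green} at $s=\alpha\gamma$ gives $\alpha g\ge-s-\sum_{i\ge2}e^{-s\la_i}/\la_i\ge-s-\alpha^2\gamma^2/s$. That is,
\begin{equation}\label{e:neg}
\omega\le2\gamma.
\end{equation}
Let $\mathbf g_S$ be the restriction of $g$ to $S\times S$, and let $\cp(S):=\alpha/\alpha_S$. By Lemma \ref{l:eq}, $\cp(S)=\one^T\mathbf g_S^{-1}\one$. In particular $\cp(\{x,y\})=2/(1+g(x,y))$.

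\begin{lemma}\label{l:ST}
For a spectrally transient sequence:
\begin{itemize}
\item[(a)] $\gamma\log n\to0$.
\item[(b)] For each $\eps>0$, $|\{y:|g(o,y)|>\eps\}|\le n^{o(1)}$.
\item[(c)] For each $A>0$ there is $\eps>0$ such that $\langle n^{A|g|}\one_{\{|g|\le\eps\}}\rangle\lesssim1$.
\item[(d)] For $|S|\le4$, all eigenvalues of $\mathbf g_S$ are at least $c$. In particular $\rho\le1-c$.
\item[(e)] For $|S|\le4$ and $1\le u\lesssim\log n$, we have $\P(S\subset U(t))=e^{-u\,\cp(S)}(1+O(u\gamma^2))$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{e:ST} there are $j_0=n^{1-o(1)}$ and $\eta\to0$ with $1/\la_j\le\eta\alpha/(j\log n)$ for $2\le j\le j_0$. Write $g=g_1+g_2$, where $g_1$ comes from the eigenvalues smaller than $\la_{j_0}$. By \eqref{e:HY},
\[\|g_1\|_r\le\frac{\eta r}{\log n}\quad(r\ge2),\qquad\|g_1\|_\infty\le\eta,\qquad\|g_2\|_2^2\le\frac1{\alpha\la_{j_0}}\le\frac1{j_0}.\]
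This gives (a), and also (b) by Chebyshev's inequality. Expanding the exponential shows that $\langle n^{A|g_1|}\rangle\to1$. The set where $|g_2|>1/\log n$ has density at most $n^{-1+o(1)}$, so (c) holds with $\eps=1/(2A)$. For (d), let $v$ be supported on $S$. As $\la_i\le2$,
\[v^T\mathbf g_Sv\ge\frac1{2\alpha}\Big(n\sum_xv_x^2-\Big(\sum_xv_x\Big)^2\Big)\ge\frac{n-4}{2\alpha}\sum_xv_x^2.\]

For (e), let $\tau_1\ge\tau_2\ge\cdots$ be the inverse eigenvalues of $L$ restricted to $S^c$, with orthonormal eigenfunctions $\psi_j$. Let $\tau$ equal $\tau_j$ with probability $a_j:=\pi(\psi_j)^2$, and $0$ with the remaining probability $\pi(S)$. Then $\P(T_S>t)=\E[e^{-t/\tau}]$, $\E[\tau]=\alpha_S$ and $\E[\tau^2]=\pi(h_S^2)$. Lemma \ref{l:eq} gives $\mathrm{Var}(\tau)=\mathrm{Var}_\pi(h_S)\le\alpha^2\gamma^2$, and (d) gives $\alpha_S\asymp\alpha$. The span of $\psi_1,\psi_2$ contains a nonzero function of mean zero, so $\tau_2\le\rel\le\alpha\gamma$. By Chebyshev's inequality $1-a_1\lesssim\gamma^2$. Finally $\tau_2\le\alpha_S\le\tau_1\le\alpha_S/a_1$, and (e) follows.
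\end{proof}

Assume \eqref{e:ST} and $1\le u\lesssim\log n$. By \eqref{e:neg} and (a) we have $ug\ge-o(1)$. Since $p^{1/(1+g)}=p\,e^{ug/(1+g)}$ and $g\le1$, comparing term by term gives
\begin{equation}\label{e:Delta}
\Delta\asymp\sum_{x\ne y}p^{2/(1+g(x,y))}\min\{1,u^2g(x,y)^2\},\qquad(npu\gamma)^2\lesssim\Delta+np^2u^2.
\end{equation}
In particular, the quantity $\cE$ of Theorem \ref{t:3} satisfies $\cE\lesssim\Delta+np^2u^2$.

\subsection{Graphs of bounded degree}
Consider a connected vertex-transitive graph of degree $d$ and diameter $D$, and let $\beta(r)$ be the size of a ball of radius $r$. We use the following theorem of Tessera and Tointon, in the form stated in the introduction of \cite{TT2} (see also \cite[Corollary 1.5]{TT1}). For each $k\in\mathbb N$ there are $c_k,C_k>0$ such that, if $\beta(r)\le c_kr^{k+1}$ for some $r\ge1$, then $\beta(r')\le C_k(r'/r)^k\beta(r)$ for all $r'\ge r$. Taking $r'=D$, we get
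\begin{equation}\label{e:vol}
\beta(r)\gtrsim\min\{r^{k+1},n(r/D)^k\},\qquad1\le r\le D.
\end{equation}

\begin{lemma}\label{l:bd}
If $d$ is bounded then, for $k\in\{2,3\}$ and all $j\ge2$,
\begin{equation}\label{e:eig}
\la_j\gtrsim\min\{(j/n)^{2/(k+1)},\ j^{2/k}/D^2\}.
\end{equation}
Moreover $\rel\lesssim D^2\lesssim\rel+\sqrt n$, $\ \alpha\lesssim n+D^2\log n$, and $\rho\gtrsim1$. If $\rel\log n=o(n)$, then \eqref{e:ST} holds and $|\{y:|g(o,y)|>\eps\}|\lesssim1$ for each $\eps>0$.
\end{lemma}
\begin{proof}
Let $F(x):=(\phi_i(x):0<\la_i\le\la_j)$. This vector has dimension $M\ge j-1$, and $|F(x)|^2=M$. By transitivity, $|F(x)-F(y)|^2\le2dM\la_j$ for neighbours $x,y$. Hence $F(o)\cdot F(y)\ge M/2$ on the ball of radius $r:=\lfloor(2d\la_j)^{-1/2}\rfloor$ around $o$. Since $\sum_yF(y)=0$ we get $r<D$, which for $j=2$ gives $\rel\lesssim D^2$. Since $\sum_y(F(o)\cdot F(y))^2=nM$ we get $M\le4n/\beta(r)$. If $r\ge1$, then \eqref{e:vol} yields \eqref{e:eig}. If $r=0$, then $\la_j\gtrsim1$.

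If $D^4\ge n$, then $\beta(\lfloor D/4\rfloor)\gtrsim n$ by \eqref{e:vol} with $k=3$. The distance from $o$ then has variance $\gtrsim D^2$ and Dirichlet form at most $\frac12$, so $\rel\gtrsim D^2$. The bound on $\alpha$ follows from \eqref{e:eig} with $k=2$.

The mean of $\E_y[T_o]$ over the neighbours $y$ of $o$ is $n-1$, so $\rho\ge1-(n-1)/\alpha$. Summing the inequality $1/\la\ge1+(1-\la)+\frac12(1-\la)^2$ over the nonzero eigenvalues gives $\alpha\ge n-2+\frac12(n/d-1)$. Thus $\rho\gtrsim1$.

Now let $\rel\log n=o(n)$. Then $D^2\log n=o(n)$, and \eqref{e:eig} with $k=2$ gives \eqref{e:ST}. Split $g=g_1+g_2$ as in Lemma \ref{l:ST}, but at $j_0=\lceil\zeta n\rceil$ for a small fixed $\zeta$. Then $\|g_1\|_\infty\le C\zeta^{1/3}+o(1)\le\eps/2$ and $\|g_2\|_2^2\le1/(\alpha\la_{j_0})\lesssim1/n$. The last claim follows from Chebyshev's inequality.
\end{proof}

\section{Proof of Theorem \ref{t:3}}\label{s:up}
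In this section constants depend only on $K$, and time is measured in units of $\alpha$. Thus $t$ becomes $u$ and the generator becomes $\mathcal L:=-\alpha L$. With $\nu_y:=\alpha/\alpha_y\in[1/K,K]$ we have
\begin{equation}\label{e:poisson}
\mathcal Lg(\cdot,y)(x)=\nu_y\quad(x\ne y),\qquad g(y,y)=1.
\end{equation}
For $A\subset V$ and a nonnegative vector $\tau$, the \emph{thinning} $A^\tau$ keeps each $y\in A$ with probability $e^{-\tau_y}$, independently of everything else. We write $X[a,b]$ for the set of states visited during $[a,b]$.

\subsection{One stretch of time}
Fix $B\subset V$. For distinct $z,y\in B$, split $g(z,y)=N(z,y)+N'(z,y)$ in any way, and let $N=N'=0$ on the diagonal. With all sums taken over $B$, put
\[r_z^2:=\sum_yN(z,y)^2,\qquad\delta^2:=\sum_zr_z^2,\qquad\delta':=\sum_{z,y}|N'(z,y)|,\qquad b(v)^2:=\sum_yg(v,y)^2.\]

\begin{propo}\label{p:one}
Let $x\notin B$, $\ell\in(0,1]$, $J\in\mathbb N$ and $\eps_*\in(0,1]$. Let $\eps\in[\eps_*,\infty)^B$ satisfy
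\begin{equation}\label{e:room}
16(J+1)r_z^2\le\min\{\eps_z,1\}\qquad\text{for all }z\in B.
\end{equation}
Then, for the chain started at $x$,
\begin{multline*}
\TV\big((B\setminus X[0,\ell])^\eps,\ B^{\eps+\ell\nu}\big)\lesssim\int_0^\ell\frac{\delta+\sqrt{|B|}\,\E_x[b(X_s)]}{\eps_*+\ell-s}\,ds\\
+\frac{b(x)+\E_x[b(X_\ell)]+2^{-J}|B|}{\sqrt{\eps_*}}+\frac{\delta'}{\eps_*}.
\end{multline*}
\end{propo}
\begin{proof}
Fix $f:2^B\to[-1,1]$. Let $F_s(A):=\E[f(A^{\eps+(\ell-s)\nu})]$ and $A_s:=B\setminus X[0,s]$. We must bound $|\E_x[F_\ell(A_\ell)]-F_0(B)|$.

For a function $G$ on $2^B$, let $\nabla_yG(A):=G(A\setminus\{y\})-G(A)$. These operators commute, $\nabla_y^2=-\nabla_y$, and $\nabla_yG(A)=0$ if $y\notin A$. Write $\nabla_S:=\prod_{y\in S}\nabla_y$. Note that $\partial_sF_s=-\sum_z\nu_z\nabla_zF_s$. Suppressing the dependence on $s$, define
\[c^0_z:=\nabla_zF_s,\qquad c^{k+1}_z:=\sum_yN(z,y)\nabla_zc^k_y,\qquad c_z:=\sum_{k=0}^{J-1}c^k_z.\]

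\emph{Step 1: $\ell^2$ bounds.} Fix $s$ and $A$, and let $\theta_y:=e^{\eps_y+(\ell-s)\nu_y}-1$. If a point is kept with probability $q$, and $f$ depends on that point only, then $\nabla F=q\nabla f$ and $\theta(\nabla F)^2=q(1-q)(\nabla f)^2$. Applying this in each coordinate shows that $\prod_{y\in S}\theta_y\cdot(\nabla_SF_s(A))^2$ is the squared Fourier coefficient of $f$ at $S$, for the law of the thinning of $A$. By Parseval's identity these numbers sum to at most 1.

Let $\vartheta_y:=\min\{\theta_y,1\}$ and $\vartheta_*:=\min_y\vartheta_y$. Then $\vartheta_*\ge\eps_*$ and $\vartheta_*\gtrsim\eps_*+\ell-s$. Define the seminorms
\[\|G\|_{(j)}^2:=\sum_{|S|\le j}\ \prod_{y\in S}\vartheta_y\cdot(\nabla_SG(A))^2,\]
so that $\|F_s\|_{(j)}\le1$ for all $j$. The product $\nabla_S\nabla_z$ equals $\nabla_{S\cup\{z\}}$ if $z\notin S$, and $-\nabla_S$ if $z\in S$. Therefore
\[\|\nabla_zG\|_{(j)}^2\le\frac2{\vartheta_z}\sum_{S\ni z,\ |S|\le j+1}\ \prod_{y\in S}\vartheta_y\cdot(\nabla_SG(A))^2.\]
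Summing over $z$ with weights $a_z\ge0$,
\begin{equation}\label{e:number}
\sum_za_z\|\nabla_zG\|_{(j)}^2\le2(j+1)\max_z\frac{a_z}{\vartheta_z}\cdot\|G\|_{(j+1)}^2.
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{e:number} and \eqref{e:room}, for $j\le J$ we have
\[\sum_z\|c_z^{k+1}\|_{(j)}^2\le\sum_y\sum_zr_z^2\|\nabla_zc^k_y\|_{(j)}^2\le\frac18\sum_y\|c^k_y\|_{(j+1)}^2.\]
Iterating, and then using \eqref{e:number} with $a\equiv1$, we get $\sum_z\|c^k_z\|_{(1)}^2\le8^{-k}\cdot2(k+2)/\vartheta_*$ for $k\le J$. One more use of \eqref{e:number}, with $j=0$, gives for all $k\le J$
\begin{equation}\label{e:l2}
\sum_zc^k_z(A)^2\le\frac{4\cdot4^{-k}}{\vartheta_*},\qquad\sum_{z,y}(\nabla_zc^k_y(A))^2\le\frac{8\cdot4^{-k}}{\vartheta_*^2}.
\end{equation}

\emph{Step 2: the corrected test function.} Let
\[\Phi_s(v,A):=F_s(A)+\sum_yg(v,y)c_y(A).\]
Each $c_y$ lies in the range of $\nabla_y$. So $c_y(A)=0$ for $y\notin A$, and $\nabla_yc_y=-c_y$. By \eqref{e:poisson}, for $v\notin A$,
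\[(\partial_s+\mathcal L)\Phi_s(v,A)=\sum_{k=1}^{J-1}\sum_{z,y}\nu_zN(z,y)\nabla_zc^{k-1}_y(A)-\sum_{z,y}g(v,y)\nu_z\nabla_zc_y(A).\]
Here the terms $\nu_zc^0_z$ coming from $\mathcal L$ have cancelled $\partial_sF_s$. By \eqref{e:l2} and the Cauchy--Schwarz inequality, the right side is at most $C(\delta+\sqrt{|B|}\,b(v))/\vartheta_*$ in absolute value.

When the chain hits $z\in A$, the removal of $z$ changes $\Phi$ by
\begin{align*}
\Phi_s(z,A\setminus\{z\})-\Phi_s(z,A)&=c^0_z(A)-c_z(A)+\sum_{y\ne z}g(z,y)\nabla_zc_y(A)\\
&=c^J_z(A)+\sum_yN'(z,y)\nabla_zc_y(A).
\end{align*}
Each $z$ is removed at most once. So by \eqref{e:l2} the total effect of the removals is at most $C(2^{-J}|B|/\sqrt{\eps_*}+\delta'/\eps_*)$. Also $|\Phi_s(v,A)-F_s(A)|\lesssim b(v)/\sqrt{\eps_*}$. Since $X_s\notin A_s$ at all times, Dynkin's formula for $\Phi_s(X_s,A_s)$ on $[0,\ell]$ completes the proof.
\end{proof}

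\subsection{The interpolation}
We have $\gamma^2\ge\max_y\pi(y)\ge1/n$, so $\cE\gtrsim1/n$. We may therefore assume that $n$ is large and that $\cE\le1$. Let $k:=\lceil u\rceil$, $\ell:=u/k\in[\frac12,1]$ and $J:=\lceil4\log_2n\rceil\lesssim u$. Define
\[Z_j:=U(u-j\ell)^{j\ell\nu},\qquad0\le j\le k.\]
Then $Z_0$ is the uncovered set. The set $Z_k$ is a thinning of $V\setminus\{X_0\}$, and its distance from $\bigotimes_y\Ber(p_y)$ is at most $\sum_y\pi(y)p_y\le m\gamma^2\lesssim\cE$. It remains to bound $\sum_{j<k}\TV(Z_j,Z_{j+1})$.

Let $s_j:=u-(j+1)\ell$. Put $B_0:=U(s_0)$, and $B_j:=U(s_j)^{(j-1)\ell\nu}$ for $j\ge1$. Call a pair $y\ne z$ \emph{close} if $\bar g(y,z)>1/u$. Let $N'$ equal $g$ on close pairs, let $N$ equal $g$ on the other pairs, and let $\delta_j,\delta_j',b_j$ be the quantities associated with $B_j$. By Lemma \ref{l:two} and $u\omega\le K$,
\[\P(y\in B_j)\lesssim p_y,\qquad\P(y,z\in B_j)\lesssim p_{\{y,z\}}e^{-cj\bar g(y,z)}.\]
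Let $s\ge s_j$. Reversing time from $s$ and using \eqref{e:tail} for the reversed chain, we also get $\P(y\in B_j\mid X_s)\lesssim p_y$. Consequently
\begin{equation}\label{e:exp}
\E|B_j|\lesssim m,\qquad\E[b_j(X_s)^2]\lesssim m\gamma^2,\qquad\E[\delta_j^2]\lesssim\frac\cE{u^2},\qquad\sum_j\E[\delta'_j]\lesssim\cE.
\end{equation}
The last bound uses $\sum_j\bar g\,e^{-cj\bar g}\lesssim1$. Note also that $\sqrt m\,\gamma\lesssim m\gamma\le\sqrt\cE/u$.

\emph{The steps $j\ge1$.} Take $\eps:=\ell\nu$ and $\eps_*:=1/(2K)$. In law,
\[Z_j=(B_j\setminus X[s_j,s_j+\ell])^\eps,\qquad Z_{j+1}=B_j^{\eps+\ell\nu}.\]
By Markov's inequality, \eqref{e:room} fails with probability $\lesssim J\,\E[\delta_j^2]\lesssim\cE/u$. When it holds, apply Proposition \ref{p:one} conditionally on $B_j$ and on $X_{s_j}$, which is not in $B_j$. By \eqref{e:exp} and the Cauchy--Schwarz inequality,
\[\TV(Z_j,Z_{j+1})\lesssim\sqrt\cE/u+n^{-3}+\E[\delta_j'].\]
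The sum over $j\ge1$ is $O(\sqrt\cE)$.

\emph{The step $j=0$.} Here no thinning is available, so we add a little. Take
\[\eps_*:=\frac{\cE^{1/3}}{Km},\qquad\eps_y:=\eps_*+16(J+1)r_y^2\quad(y\in B_0).\]
Thinning a subset of $B_0$ by $\eps$ changes it with probability at most $\sum_{y\in B_0}\eps_y$, whose expectation is $O(\cE^{1/3})$. Except with probability $O(\cE)$, the set $B_0$ contains no close pair and $16(J+1)\delta_0^2\le1$. On this event $\delta_0'=0$ and \eqref{e:room} holds. Since $\log(2/\eps_*)\lesssim\log n\lesssim u$, Proposition \ref{p:one} and \eqref{e:exp} give
\[\TV(Z_0,Z_1)\lesssim\cE^{1/3}+u\cdot\frac{\sqrt\cE}u+\frac{\sqrt m\,\gamma+n^{-3}}{\sqrt{\eps_*}}\lesssim\cE^{1/3}.\]
This proves Theorem \ref{t:3}.\qed

\section{Proof of Theorems \ref{t:1} and \ref{t:2}}\label{s:low}

\subsection{A statistic of pairs}
One statistic detects both the local and the global obstruction.

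\begin{propo}\label{p:pairs}
Consider a spectrally transient sequence with $1\le u\le\log n+O(1)$. Suppose that there is $q\le p$ with $(q/p)^2\Delta\asymp1$ and $nq^2u^2\lesssim1$. Then $\TV(U(t),\Ber(\tilde p))\not\to0$ for every choice of $\tilde p$.
\end{propo}
\begin{proof}
Let $U'$ keep each point of $U(t)$ independently with probability $q/p$. In this proof $m:=nq$ and $\xi:=u\gamma$. By Lemma \ref{l:ST}(a) and \eqref{e:Delta}, $\xi\to0$ and $(m+1)\xi\lesssim1$. Let $\kappa(S):=e^{u(|S|-\cp(S))}$. By Lemma \ref{l:ST}(e),
\begin{equation}\label{e:corr}
\P(S\subset U')=q^{|S|}\kappa(S)(1+O(\xi^2)),\qquad|S|\le4.
\end{equation}
Suppose that $S$ is partitioned into sets $S_i$. Let $E$ consist of the entries of $\mathbf g_S$ between different parts, and let $e:=(\mathbf g_S-E)^{-1}\one$. The resolvent identity gives $\cp(S)=\sum_i\cp(S_i)-e^TEe+e^TE\mathbf g_S^{-1}Ee$. By Lemma \ref{l:ST}(d), $\|e\|\lesssim1$ and
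\begin{equation}\label{e:split}
\kappa(S)=\prod_i\kappa(S_i)\cdot\exp\big(u\,e^TEe+O(u\|E\|^2)\big).
\end{equation}
In particular, the last factor is at most $\exp(C_1u\max|E|)$ for a constant $C_1$.

Call a pair $x\ne y$ \emph{close} if $g(x,y)>1/u$, and \emph{far} otherwise. Far pairs satisfy $u|g|\le1$, by \eqref{e:neg}. A \emph{cluster} is a set connected by close pairs. By \eqref{e:split}, $\kappa(S)$ is at most a constant times the product of $\kappa$ over the maximal clusters of $S$.

\emph{Step 1: clusters are rare.} Let $M_j$ be the sum of $q^j\kappa(S)$ over all clusters $S$ of size $j$. We claim that $M_2,M_3,M_4\lesssim1$. For $M_2$ this is \eqref{e:Delta}.

Take $\eps$ from Lemma \ref{l:ST}(c) with $A=4C_1$. Call a close pair \emph{strong} if $g>\eps$. First consider the sets of size $j\in\{3,4\}$ which are connected by strong pairs. By Lemma \ref{l:ST}(b) there are at most $n^{1+o(1)}$ of them. If there are any, then $\rho>1/u$, and so $nq^2e^{2u\rho/(1+\rho)}\lesssim M_2$. For such a set,
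\[\cp(S)\ge\frac{j^2}{\one^T\mathbf g_S\one}\ge\frac3{1+2\rho}\ge\frac2{1+\rho}+c,\]
with $c\in(0,1)$, because $\rho$ is bounded away from 1. As $qe^u\le1$ and $q\lesssim n^{-1/2}$, these sets contribute at most $n^{o(1)}(qe^u)^{j-2}e^{-cu}\le n^{o(1)}q^c=o(1)$.

Any other cluster $S$ of size 3 or 4 has $r\ge2$ components $S_i$ with respect to strong pairs. Join them by a spanning tree of close pairs which includes a pair with the largest value of $g$ between different components. Then $\kappa(S)$ is at most $\prod_i\kappa(S_i)$ times the product, over the tree, of $w:=e^{C_1ug}\one_{\{1/u<g\le\eps\}}$. By the inequalities of H\"older and Chebyshev,
\[\langle w\rangle\le\langle\one_{\{g>1/u\}}\rangle^{3/4}\,\langle e^{4C_1u|g|}\one_{\{|g|\le\eps\}}\rangle^{1/4}\lesssim\xi^{3/2}.\]
Now sum over the positions of the components, starting from the leaves of the tree and using transitivity. Each edge of the tree contributes $O(\langle w\rangle)$, each singleton contributes $m$, and each larger component contributes $O(1)$. There are at most $\frac32(r-1)$ singletons, since $r\ge3$ if all components are singletons. The total is $\lesssim((m+1)\xi)^{3(r-1)/2}\lesssim1$. This proves the claim. It follows that $\E|U'|^4\lesssim(m+1)^4$.

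\emph{Step 2: the statistic and its mean.} Let $f:=ug$ on far pairs, and $f:=0$ on close pairs and on the diagonal. Since $\langle g\rangle=0$, and $ug\ge1$ on the pairs that we removed,
\[\langle f^2\rangle\le\xi^2,\qquad|\langle f\rangle|\le\xi^2,\qquad\langle\one_{\mathrm{close}}\rangle\le\xi^2.\]
Let $\psi:=f+\one_{\mathrm{close}}$, and let $\bar\psi=O(\xi^2)$ be its average over pairs of distinct points. Define
\[W(A):=\sum_{x\ne y\in A}(\psi(x,y)-\bar\psi).\]
Write $\kappa_{xy}:=\kappa(\{x,y\})=e^{2ug(x,y)/(1+g(x,y))}$. The sums over $x\ne y$ of $q^2|\kappa_{xy}-1|$ and of $q^2|\psi-\bar\psi|\kappa_{xy}$ are $O(m^2\xi+1)$, and $\xi^2(m^2\xi+1)\to0$. As $\psi-\bar\psi$ sums to zero, \eqref{e:corr} and \eqref{e:Delta} give
\begin{equation}\label{e:mean}
\E[W(U')]=q^2\sum_{x\ne y}\psi(x,y)(\kappa_{xy}-1)+o(1)\asymp(q/p)^2\Delta\asymp1.
\end{equation}

\emph{Step 3: $\E[W(U')^2]\lesssim1$.} By Step 1, both the number of close pairs in $U'$ and $\bar\psi|U'|^2$ have bounded second moments. It remains to treat $\sum_{x,y\in U'}f_{xy}$, where we now write arguments as subscripts. Its square is a sum of terms $f_{xy}^2$, $f_{xy}f_{xz}$ and $f_{xy}f_{zw}$, in which different letters denote different points. The terms $f_{xy}^2$ contribute $O(m^2\xi^2)$.

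Consider the triples and quadruples which contain a close pair. In a nonzero term, each point that forms a maximal cluster by itself is joined by a factor $f$ to a larger cluster. Summing over such a point gives a factor $m\langle|f|\rangle\le m\xi$. Each larger cluster gives a factor $M_j$, and any remaining $|f|$ is at most 1. So these terms contribute $O(1)$.

In the remaining terms all pairs are far, and $\kappa\lesssim1$. The error in \eqref{e:corr} contributes $O(\xi^4(m^3+m^4))=O(1)$, so we may ignore it.

For a triple, $\kappa=1+O(u|g_{xy}|+u|g_{xz}|+u|g_{yz}|)$. Extend the sum of $f_{xy}f_{xz}$ to all $(x,y,z)\in V^3$. The nonzero added terms have $ug_{yz}\ge1$, so they are absorbed by the error. By the Cauchy--Schwarz inequality the triples contribute $O(m^3\langle f\rangle^2+m^3\xi^3)=O(1)$.

For a quadruple, let $\Sigma$ be the sum of the four values of $g$ between $\{x,y\}$ and $\{z,w\}$, and let $\Sigma_2$ be the sum of their squares. By \eqref{e:split},
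\[\kappa(\{x,y,z,w\})=\kappa_{xy}\kappa_{zw}\Big(1+\frac{2u\Sigma}{(1+g_{xy})(1+g_{zw})}\Big)+O(u^2\Sigma_2).\]
The error contributes $O(m^4\langle|f|\rangle^2\xi^2)=O(1)$. Extend the sum of the main term, times $f_{xy}f_{zw}$, to all of $V^4$. The nonzero added terms have $u^2\Sigma_2\ge1$, so again they are absorbed by the error. In the full sum the part containing $\Sigma$ vanishes. For instance, in the term with $g_{xz}$ the sums over $y$ and $w$ are constants by transitivity, and $\sum_{x,z}g_{xz}=0$. What is left is
\[\Big(q^2\sum_{x\ne y}f_{xy}\kappa_{xy}\Big)^2\lesssim m^4\big(|\langle f\rangle|+\langle f^2\rangle\big)^2\lesssim1.\]

\emph{Step 4: conclusion.} Suppose that $\TV(U(t),\Ber(\tilde p))\to0$. Then $\TV(U',\tilde U)\to0$, where $\tilde U\sim\Ber(\tilde q)$ and $\tilde q:=\tilde pq/p$. Since $\E|U'|\lesssim m$, this forces $n\tilde q\lesssim m+1$. The kernel $\psi-\bar\psi$ is symmetric and its off-diagonal row sums vanish. Hence $\E[W(\tilde U)]=0$ and $\E[W(\tilde U)^2]\lesssim(n\tilde q\xi)^2\lesssim1$. If two sequences of random variables are bounded in $L^2$ and their total variation distance vanishes, then so does the difference of their means. This contradicts \eqref{e:mean}.
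\end{proof}

\subsection{Graphs with a large relaxation-time}
When \eqref{e:ST} fails we do not use moments of $U(t)$. Instead we resample the end of the walk.

\begin{propo}\label{p:slow}
For vertex-transitive graphs of bounded degree with $\rel\log n\gtrsim n$, if $t\ge\alpha$ and $np\ge(\log n)^5$, then $\cD(t)\not\to0$.
\end{propo}
\begin{proof}
By Lemma \ref{l:bd}, $\rel\asymp D^2$ and $\alpha\lesssim\rel\log n$. By \eqref{e:eig} with $k=2$, the eigenvalue $\la_2$ has bounded multiplicity. Hence $\phi:=\phi_2$ satisfies $\max|\phi|\lesssim1$. Let $Y(A):=\sum_{y\in A}\phi(y)$.

Let $s:=\zeta\rel\le t$ for a small fixed $\zeta$, and put $R:=X[0,s]$ and $\bar r:=\E|R|$. Recall that $\P(T_y>s)\le\exp(-s/\max h_y)$ for reversible chains, and that $\max h_y\le2\alpha$ for transitive ones (see \cite[\S3]{H}). So $\bar r\gtrsim\zeta n/\log n$. The strong Markov property and transitivity give $\E|R|^2\le2\bar r^2$. Doob's inequality for the martingale $e^{\la_2v}\phi(X_v)$ gives $\E[\sup_{v\le s}|\phi(X_v)-\phi(X_0)|^2]\lesssim\zeta$. As the law of $|R|$ does not depend on $X_0$, for small $\zeta$ we obtain
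\[\E[\phi(X_s)Y(R)]=\E[\phi(X_0)Y(R)]\ge(1-C\sqrt\zeta)\bar r\ge\bar r/2,\]
where the equality is by reversibility. From now on $\zeta$ is fixed.

Let $X^1,X^2$ be two conditionally independent continuations of the walk from time $t-s$ to time $t$. Let $R^1,R^2$ be their ranges, and let $\Xi:=Y(R^1)-Y(R^2)$. Then
\[\E[\Xi\,\phi(X^1_t)]=(1-e^{-\zeta})\,\E[\phi(X_0)Y(R)]\gtrsim\bar r,\qquad\E[\Xi^2]\lesssim\bar r^2.\]
By the Paley--Zygmund inequality, $|\Xi|\ge cn/\log n$ with probability at least $c$.

Put $\Theta:=\sqrt{np}\log n$. Call a set $A$ \emph{typical} if $|Y(A)|\le\Theta$ and
\[\max_x\P_x\big(|Y(A\cap R)-pY(R)|>\Theta\big)\le1/n.\]
For $A\sim\Ber(p)$ and a fixed set $S$, Bernstein's inequality gives $\P(|Y(A\cap S)-pY(S)|>\Theta)\le n^{-3}$. As $Y(V)=0$, Markov's inequality and a union bound over $x$ show that $\Ber(p)$ is typical with high probability.

Suppose that $\cD(t)\to0$. Then both sets $U^i:=U(t-s)\setminus R^i$ are typical with high probability. Given $U^1$ and $X_{t-s}$, the set $R^2$ is the range of a walk of duration $s$ from $X_{t-s}$, and the same holds with the indices exchanged. Since
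\[Y(U^1)-Y(U^2)=Y(U^1\cap R^2)-Y(U^2\cap R^1),\]
we get $p|\Xi|\le4\Theta$ with high probability. But $np\ge(\log n)^5$ implies $\Theta/p=o(n/\log n)$, a contradiction.
\end{proof}

\subsection{Conclusion of the proofs}
\textbf{Proof of Theorem \ref{t:2}.} The assumptions give $u\asymp\log n$ and $np^2u^2\to0$. By \eqref{e:neg} and Lemma \ref{l:ST}(a), Theorem \ref{t:3} applies. If $\Delta\to0$, then $\cE\to0$ by \eqref{e:Delta}, and so $\cD(t)\to0$. If $\Delta\gtrsim1$ along a subsequence, apply Proposition \ref{p:pairs} with $q:=p\min\{1,\Delta^{-1/2}\}$.

Now let $p=n^{-a}$ with $a\in(\frac12,1]$. Note that $(npu\gamma)^2\asymp p^2u^2\sum_{i\ge2}\la_i^{-2}$. Split the sum in \eqref{e:Delta} at $|g|=\eps$. By Lemma \ref{l:ST}(b), for every $\eps>0$,
\[\Delta\lesssim n^{2\eps}(npu\gamma)^2+n^{1+o(1)}p^{2/(1+\rho)}.\]
So $\Delta\to0$ if $a>a_{**}$. Conversely, $(npu\gamma)^2\lesssim\Delta+o(1)$, and $np^{2/(1+\rho)}\lesssim\Delta$ whenever $\rho\gtrsim1$. So $\Delta$ is unbounded if $a<a_{**}$.\qed

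\textbf{Proof of Theorem \ref{t:1}.} By passing to subsequences we may assume that $\rel\log n\gtrsim n$ or that $\rel\log n=o(n)$. In the first case $np\ge(\log n)^5$, so \eqref{e:crit} fails, and $\cD(t)\not\to0$ by Proposition \ref{p:slow}.

In the second case, Lemma \ref{l:bd} gives \eqref{e:ST} and $\rho\gtrsim1$. Hence $np^2u^2\lesssim np^{2/(1+\rho)}\lesssim\Delta$. By \eqref{e:Delta}, also $(pu\,\rel)^2\lesssim(npu\gamma)^2\lesssim\Delta$. If $\Delta\to0$, it follows that $u\asymp\log n$ and that \eqref{e:crit} holds. Moreover $\cE\lesssim\Delta\to0$, so $\cD(t)\to0$ by Theorem \ref{t:3}. If $\Delta\gtrsim1$ along a subsequence, Proposition \ref{p:pairs} applies with $q:=p\min\{1,\Delta^{-1/2}\}$.

It remains to show that \eqref{e:crit} implies $\Delta\to0$. The first condition gives $np^2\le n^{-c}$. Fix $r\in(2,3)$ so close to 2 that $n^{2-2/r}p^2u^2\to0$. As $r'\in(\frac32,2)$, the bounds \eqref{e:HY} and \eqref{e:eig} with $k=3$ give
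\[\|g\|_r\lesssim\frac1n(D^{2r'}+n)^{1/r'}\lesssim\frac{D^2}n+n^{-1/r}\lesssim\frac\rel n+n^{-1/r}.\]
By H\"older's inequality and Lemma \ref{l:ST}(c), there is $\eps>0$ with $\langle g^2e^{2u|g|}\one_{\{|g|\le\eps\}}\rangle\lesssim\|g\|_r^2$. By Lemma \ref{l:bd}, only $O(1)$ vertices $y$ have $|g(o,y)|>\eps$. Therefore
\[\Delta\lesssim(pu\,\rel)^2+n^{2-2/r}p^2u^2+np^{2/(1+\rho)}\to0.\tag*{\qed}\]

\section{Analysis of Example \ref{ex}}\label{s:ex}
The maximum defining $\rho$ is attained at a pair of neighbours, since a walk must visit a neighbour of $y$ before it hits $y$.

For the tori in (i) and (ii) we have $\rel\asymp N^2$. The Fourier expansion of $\frac\alpha ng(o,y)$ is a Riemann sum for the Green function $G(y)$ of $\Z^d$, with $d=3$ in (i). By \eqref{e:eig}, the $\zeta n$ smallest nonzero eigenvalues contribute $O(\zeta^{1/3})+o(1)$ to it, so the sum converges to $G(y)$. Thus $\rho\to G(e_1)/G(0)=\varrho_d$, where $e_1$ is a unit vector. The second term in \eqref{e:astar} tends to $2/(2+b)$ in (i) and to $2/d$ in (ii). In (ii) it is the smaller term. This is clear for $d\ge4$, and for $d=3$ it holds because $\varrho_3=0.3405\ldots>\frac13$. In (i), Lemma \ref{l:ST}(e) shows that the expected number of adjacent uncovered pairs vanishes for $a>\frac{1+\varrho_3}2$.

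The hypercube has $\rel\asymp\log n$ and $\alpha\sim n$. So \eqref{e:ST} holds, $\rho=1-(n-1)/\alpha\to0$, and $\sum_{i\ge2}\la_i^{-2}=n^{1+o(1)}$. Hence $a_{**}=\frac12$, which gives (iii).

In (iv), $|H_s(x,y)-1/n|\le e^{-cs}$ and balls of fixed radius are trees. By \eqref{e:green}, uniformly in $x\ne y$,
\[\alpha_y\sim\frac{d-1}{d-2}\,n,\qquad g(x,y)\le\frac1{d-1}+o(1),\qquad\omega\lesssim\frac{\log n}n,\qquad\sum_zg(z,y)^2\lesssim1.\]
Lemma \ref{l:eq} then gives $\alpha/\alpha_{\{x,y\}}\ge2(d-1)/d-o(1)$. So $\cE\le n^{1-2a(d-1)/d+o(1)}$, and Theorem \ref{t:3} applies. In the transitive case $\rho\to1/(d-1)$, and sharpness follows from \eqref{e:astar}.\qed

\end{document}
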